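\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Conjecture}[Thm]{Conjecture}
\newenvironment{pf}[1]{\par\medskip\noindent\textbf{proof}(#1): }{\hfill$\Box$\par\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\an}[1]{\langle #1\rangle}

\begin{document}
\title{On the Hofer-Zehnder conjecture without semisimplicity:\\ elliptic orbits and four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a Hamiltonian diffeomorphism with finitely many periodic points on a closed weakly monotone symplectic manifold. We prove that if one of these points is elliptic and non-resonant, then the number of fixed points of every iterate, counted homologically, equals the total Betti number, and the manifold is simply connected. Nothing is assumed about the quantum cohomology or about the other periodic points. For maps with only non-degenerate periodic points, we deduce the Hofer-Zehnder conjecture on all closed symplectic four-manifolds and the Conley conjecture on all non-rational ones. The main tool is an estimate for $p$-th powers in the filtered pair of pants algebra.
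\end{abstract}

\section{Introduction and main results}

This section describes the problem and our results. Franks \cite{Fr} proved that an area-preserving map of $S^2$ isotopic to the identity has either two or infinitely many periodic points. Hofer and Zehnder \cite[p.~263]{HZ} proposed a similar dichotomy for every closed symplectic manifold $(M,\omega)$. For a field $\mathbb{K}$ and a Hamiltonian diffeomorphism $\phi$ with finitely many fixed points, put
\[
N(\phi;\mathbb{K})=\sum_{x\in\mathrm{Fix}(\phi)}\dim HF^{loc}(\phi,x;\mathbb{K}),\qquad B(M;\mathbb{K})=\dim H^*(M;\mathbb{K}).
\]
The sum includes fixed points with non-contractible orbits, and a non-degenerate fixed point contributes $1$. Floer theory gives $N\ge B$. Following Shelukhin \cite{Sh}, we read the conjecture homologically.

\begin{Conjecture}[Hofer-Zehnder conjecture]\label{HZ}
If $N(\phi;\Q)>B(M;\Q)$, then $\phi$ has infinitely many periodic points.
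\end{Conjecture}

Shelukhin \cite{Sh} proved this, for contractible orbits, on monotone manifolds with semisimple even quantum cohomology. Atallah and Lou \cite{AL} extended his theorem to weakly monotone manifolds. Bai and Xu \cite{BX} treated all toric manifolds by deforming the quantum cohomology to a semisimple ring. In each of these proofs semisimplicity supplies a uniform bound on the torsion of Floer cohomology.

A second line of work, begun by G\"urel \cite{Gu}, concerns non-contractible orbits. Sugimoto \cite{Su} proved that on a weakly monotone manifold one orbit of infinite order in $H_1(M;\Z)$, with non-zero local Floer cohomology, forces infinitely many periodic orbits. Bai, Shelukhin, Wilkins and Xu \cite{BSWX} extended this to all closed symplectic manifolds. Finally, Conjecture \ref{HZ} is automatic where the Conley conjecture holds, that is, where every Hamiltonian diffeomorphism has infinitely many periodic points. This is so if no spherical class has both positive area and positive Chern number \cite{GG2}.

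We replace semisimplicity by a condition on the linearization at one periodic point. Let $\dim M=2n$. A point $x$ of period $k$ is \emph{elliptic} if all eigenvalues of $d\phi^k|_x$ have modulus one. The semisimple part of $d\phi^k|_x$ is then conjugate in $Sp(2n)$ to $\mathrm{diag}(e^{-2\pi i\alpha_1},\dots,e^{-2\pi i\alpha_n})$. We call $\alpha_1,\dots,\alpha_n$ the angles of $x$.

\begin{Def}
An elliptic periodic point is non-resonant if $m_1\alpha_1+\dots+m_n\alpha_n\notin\Z$ whenever $m_1,\dots,m_n$ are non-negative integers, not all zero.
\end{Def}

This holds for almost all angles. Relations with mixed signs, such as $\alpha_1=\alpha_2$, are allowed. Our main result is the following.

\begin{Thm}\label{main}
Let $(M,\omega)$ be a closed connected weakly monotone symplectic manifold. Suppose that $\phi\in\mathrm{Ham}(M,\omega)$ has finitely many periodic points and that one of them is elliptic and non-resonant. Then:
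\begin{enumerate}
\item $N(\phi^k;\Q)=B(M;\Q)$ for every $k\ge1$;
\item $M$ is simply connected.
\end{enumerate}
\end{Thm}

So Conjecture \ref{HZ} holds on these manifolds for every map with a non-resonant elliptic periodic point. The other periodic points may be arbitrarily degenerate. Unlike the Birkhoff-Lewis theorem \cite{Mo}, Theorem \ref{main} involves no twist condition, and it is not a local statement: the map may be a linear rotation near $x$. A generic element of a Hamiltonian torus action with isolated fixed points satisfies its hypotheses on $\phi$.

\begin{Cor}
On a closed connected weakly monotone symplectic manifold which is not simply connected, every Hamiltonian diffeomorphism with a non-resonant elliptic periodic point has infinitely many periodic points.
\end{Cor}

For such maps, therefore, any non-contractible orbit forces infinitely many periodic orbits, even if its class is torsion or its local Floer cohomology vanishes. In contrast to \cite{Su}, we do not determine the homotopy classes of these orbits.

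In dimension four no elliptic point needs to be assumed.

\begin{Thm}\label{four}
Let $(M,\omega)$ be any closed connected symplectic four-manifold. Suppose that $\phi\in\mathrm{Ham}(M,\omega)$ has finitely many periodic points and that all its positive iterates are non-degenerate. Then $\phi$ has exactly $B(M;\Q)$ periodic points, and $M$ is rational, that is, $S^2\times S^2$ or a blow-up of $\mathbb{CP}^2$ at $k\ge0$ points.
\end{Thm}

We do not prove Conjecture \ref{HZ} in full. Maps without a non-resonant elliptic point are treated only in the setting of Theorem \ref{four}. Weak monotonicity is used only to construct the Floer operations. We expect that the foundations of \cite{BX2} can remove it, but we have not checked this.

Here is the idea of the proof. The torsion of Floer cohomology grows under iteration \cite[Lemma 17]{Su}. So for many $k$ the elliptic point defines a class $x_k$ in a long action window. If the angles of $\phi^k$ at $x$ are small and positive, this class behaves like a unit for the pair of pants product. Such zero-energy products were used by \c{C}ineli, Ginzburg and G\"urel \cite{CGG} to study pseudo-rotations. The same behaviour occurs for some negative $k=-m$, and we construct an actual inverse of $x_{-m}$. For this we must divide by such classes across a wall at which the Conley-Zehnder index jumps. We first divide near a $p$-power torsion point of the torus of angles, where a counting argument shows that little is lost. An estimate for $p$-th powers (Proposition \ref{power}) then carries the division to the wall.

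\section{Preliminaries}

Here we fix notation and collect the non-equivariant Floer theory that we use.

\subsection{Elementary notations}

The manifold $M$ is closed, connected and weakly monotone: every $A\in\pi_2(M)$ with $\omega(A)>0$ and $c_1(A)\ge3-n$ has $c_1(A)\ge0$. This is automatic if $n\le3$. Let $H\in C^\infty(S^1\times M)$ generate $\phi$, with $\omega(X_H,\cdot)=-dH$. For $k\in\Z$ the function $kH(kt,\cdot)$ generates $\phi^k$.

We fix a prime $p$ and work over $\F_p$. Let $\Lambda$ be the universal Novikov field of series $\sum a_iT^{\lambda_i}$ with $\lambda_i\to\infty$. Let $\val$ be its valuation, $\Lambda_0=\{\val\ge0\}$ and $\mathfrak m=\{\val>0\}$. The valuation of a vector or a matrix is the least valuation of its entries. A bar denotes reduction modulo $\mathfrak m$.

We call $\phi$ \emph{perfect} if it has finitely many periodic points, all of them are fixed, and no eigenvalue at a fixed point is a root of unity other than $1$. A map with finitely many periodic points has a perfect iterate. Non-resonance is preserved by iteration. In Sections 2 and 3 we assume that $\phi^d$ is perfect for some $d$ prime to $p$.

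\subsection{Floer cohomology theory}

For $k\ne0$ there is a $\Z_2$-graded Floer complex
\[
C_k=\overline C_k\otimes\Lambda_0,\qquad \overline C_k=\bigoplus_{x\in\mathrm{Fix}(\phi^k)}HF^{loc}(\phi^k,x),
\]
whose differential has positive valuation $\beta(k)\in(0,\infty]$. It is obtained from a small non-degenerate perturbation by correcting the actions and applying the homological perturbation lemma (\cite[Section 4]{Su}, \cite{Sh,AL}). We put $C_0=H^*(M;\Lambda_0)$, with zero differential. We have $H(C_k\otimes\Lambda)\cong H^*(M;\Lambda)$, and the non-contractible part is acyclic over $\Lambda$. Duality gives $\beta(-k)=\beta(k)$.

Since $\Lambda_0$ is a valuation ring, $C_k$ has a homogeneous basis $\{a_i,a_i',c_i\}$ with
\begin{equation}\label{normal}
da_i=T^{\beta_i}a_i',\qquad da_i'=dc_i=0 .
\end{equation}
There are $\frac12(\dim\overline C_k-B(M;\F_p))$ pairs $(a_i,a_i')$, and $\beta(k)=\min\beta_i$.

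The dimension of local Floer cohomology is unchanged by a $k$-th iteration if no eigenvalue other than $1$ is a $k$-th root of unity (\cite{GG}, \cite[Theorem C]{Sh}). Hence $\dim\overline C_{pl}=\dim\overline C_l$ for $l\ge1$. If $\phi$ is perfect, then $r=\dim\overline C_k$ is the same for all $k\ne0$.

\subsection{The pair of pants product}

Let $\Sigma$ be a Riemann surface of genus zero with cylindrical ends, one of which is the output. Let $f:\Sigma\to S^1$ have the form $f(s,t)=kt$ on each end. We call $k\in\Z$ the weight of the end. We consider the equation
\begin{equation}\label{floer}
(dv-X_{H_f}\otimes df)^{0,1}=0,\qquad v:\Sigma\to M .
\end{equation}
Its Hamiltonian connection is pulled back from $S^1$, so it is flat. The topological energy of a solution is therefore non-negative, and it vanishes only for horizontal solutions, those with $dv=X_{H_f}\otimes df$.

As in \cite{HS,Su}, we fix a generic almost complex structure and obtain transversality by a small perturbation of the Hamiltonian term. We join each end of a perturbed solution to the nearby unperturbed orbit by a short cylinder. We count the solution with weight $T^E$, where $E$ is the unperturbed topological energy of the result. For a compact family of surfaces and small perturbations, Gromov-Floer compactness shows that $E\ge0$ and that solutions with $E=0$ are close to horizontal ones (see \cite[Lemmas 5, 6 and 11]{Su}). So the operations and their homotopies are defined over $\Lambda_0$.

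For $0<L\le\infty$ put
\[
A^L_k=H(C_k/T^LC_k),\qquad A^L=\bigoplus_{k\in\Z}A^L_k ,
\]
where $T^\infty=0$. On the pair of pants with weights $k,l,k+l$, choose $f$ to vanish on a planar tree joining the rays $\{t=0\}$ of the ends. This makes $A^L$ an associative graded algebra with unit. The product on $A^L_0$ is the quantum product \cite{PSS}. It agrees with the cup product modulo $T^\hbar$, for a constant $\hbar>0$. Continuation of the unit gives $\kappa>0$ and even classes
\begin{equation}\label{cont}
e\in A_1^\infty,\quad e'\in A^\infty_{-1},\qquad ee'=e'e=T^\kappa .
\end{equation}

Let $\phi_*:A^L_k\to A^L_k$ be defined by the cylinder with $f(s,t)=kt+\chi(s)$, where $\chi$ increases from $0$ to $1$. Up to homotopy, two choices of $f$ with the same weights differ by such cylinders at the inputs. The next lemma shows that this ambiguity is harmless.

\begin{Lem}\label{comm}
On $A^L$ we have $T^\kappa(\phi_*-1)=0$ and $T^\kappa(yz-(-1)^{|y||z|}zy)=0$.
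\end{Lem}
\begin{pf}{Lemma \ref{comm}}
We use two standard relations for surfaces mapping to a circle (compare \cite{Tu}). The Dehn twist of the cylinder shows that $\phi_*=1$ on $A^L_1$. The half twist exchanging the inputs of the pants shows that
\[
yz=(-1)^{|y||z|}\phi_*^k(z)\,y\qquad(y\in A^L_k).
\]
For $z\in A^L_l$ these give $ze=\phi_*^l(e)z=ez=\phi_*(z)e$. Multiplying by $e'$ proves the first claim. The second then follows from the displayed relation.
\end{pf}

\begin{Lem}\label{lip}
If $\phi$ is perfect and $k,k+i\neq0$, then $\beta(k+i)\ge\beta(k)-\kappa|i|$.
\end{Lem}
\begin{pf}{Lemma \ref{lip}}
The torsion submodules $\mathcal T_k\subset A^\infty_k$ and $\mathcal T_{k+i}\subset A^\infty_{k+i}$ have the same number $m$ of cyclic summands. Let $0\le c<\beta(k)-\kappa|i|$. Then $T^{c+\kappa|i|}\mathcal T_k$ needs $m$ generators, and by (\ref{cont}) it is a subquotient of $T^c\mathcal T_{k+i}$. Over a valuation ring, passing to a finitely generated subquotient does not increase the number of generators. Hence $\beta(k+i)>c$.
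\end{pf}

\subsection{Local units}

Let $x$ be a non-resonant elliptic fixed point with angles $\alpha=(\alpha_1,\dots,\alpha_n)$. For $k\ne0$ it is a non-degenerate fixed point of $\phi^k$, and it gives an even generator $x_k\in\overline C_k$. Let $\an k\in(0,1)^n$ be the vector of fractional parts of $k\alpha$. We write $|\cdot|$ for the maximum norm on $\R^n$.

\begin{Def}
A local unit of level $k$ is an even class in $A^L_k$ whose reduction in $\overline C_k$ is a non-zero multiple of $x_k$.
\end{Def}

\begin{Lem}\label{unit}
If $|\an k+\an l|<1$, then a product of local units of levels $k$ and $l$ is a local unit. Here $k$ and $l$ may have either sign.
\end{Lem}
\begin{pf}{Lemma \ref{unit}}
This is the argument of \cite{Se,CGG}. The hypothesis implies $k+l\ne0$. Modulo $\mathfrak m$ only solutions of zero energy count. The only horizontal solution with $x$ as an input is $z\mapsto\phi_H^{f(z)}(x)$. Trivialize $TM$ along the orbit of $x$. For suitable real lifts of the angles,
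\[
\deg x_k=n-\mu_{CZ}(x_k)=-2\sum_j\lfloor k\alpha_j\rfloor .
\]
So the index $\deg x_{k+l}-\deg x_k-\deg x_l$ of this solution is zero. The linearized equation has the form (\ref{floer}) on $\mathbb C^n$, with a quadratic Hamiltonian. A decaying solution of it has zero energy by Stokes' theorem, so it is horizontal and hence zero. Thus our solution is regular, and $x_kx_l\equiv\pm x_{k+l}$ modulo $\mathfrak m$.
\end{pf}

\begin{Lem}\label{ray}
Let $\Gamma\subset\R^n/\Z^n$ be the closure of $\Z\alpha$. There is $\xi\in\Z^n$ with positive entries such that $s\xi\in\Gamma$ for all $s\in\R$.
\end{Lem}
\begin{pf}{Lemma \ref{ray}}
The Lie algebra of $\Gamma$ is the annihilator of the lattice $\{m\in\Z^n\mid m\cdot\alpha\in\Z\}$. If it missed the open positive orthant, the real span of this lattice would contain a non-zero vector with non-negative entries, by separation. The span is rational, so the lattice would contain such a vector too. This contradicts non-resonance. The Lie algebra is also rational, so it contains a positive integer vector.
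\end{pf}

\section{$\Z_p$-equivariant Floer theory}

We first recall the equivariant pair of pants product. We then compare it with the ordinary product and derive the estimate for $p$-th powers.

\subsection{The equivariant product}

Put $S=\Lambda_0[[u]]$. Let $\tau$ be the cyclic permutation of $C_l^{\otimes p}$, with Koszul signs, and let $\mathrm{Nm}=1+\tau+\dots+\tau^{p-1}$. The Borel complex is $(C_l^{\otimes p})^{eq}=(C_l^{\otimes p}\oplus C_l^{\otimes p}\theta)\otimes S$, with $\deg u=2$, $\deg\theta=1$ and differential
\[
y\mapsto dy+(1-\tau)(y)\theta,\qquad y\theta\mapsto-(dy)\theta+\mathrm{Nm}(y)u .
\]
If $y$ is a homogeneous cocycle, then so is $y^{\otimes p}\theta^j$ for $j=0,1$. We use the following known result.

\begin{Thm}[\cite{Se,SZ,Sh,Su}]\label{known}
For $l\ge1$ there are a complex of $S$-modules $E_l=(\overline C_{pl}\oplus\overline C_{pl}\theta)\otimes S$ and an even cochain map $\cP:(C_l^{\otimes p})^{eq}\to E_l$ with these properties.
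\begin{enumerate}
\item Setting $u=\theta=0$ gives a cochain map $E_l\to C_{pl}$.
\item For some $g>0$, the differential $d_E$ and the map $\cP$ are congruent modulo $T^g$ to matrices $d_0$ and $\cP_0$ over $\F_p[[u]]$.
\item $\cP_0$ is the sum of the local equivariant products at the fixed points, and it vanishes on tensors which involve two different fixed points. It induces an isomorphism $H((\overline C_l^{\otimes p})^{eq}[u^{-1}])\to H(\overline E_l[u^{-1}],d_0)$.
\end{enumerate}
\end{Thm}

The local isomorphism is due to Seidel for $p=2$ and to Shelukhin and Zhao in general. The weakly monotone construction is in \cite[Section 6]{Su}; see also \cite{AL,BSWX}. It makes no use of the homology class of the orbits, so we take all orbits together. Modulo $u^I$, the map $\cP$ counts solutions of (\ref{floer}) coupled to gradient lines in a finite-dimensional sphere with a free $\Z_p$-action. Its domain is the cyclic $p$-fold cover of the cylinder of weight $l$ which is branched at one point, trivial over the input and connected over the output. We have transferred everything to local Floer cohomology by the homological perturbation lemma.

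Next we need a Cartan relation. It is the filtered Hamiltonian counterpart of relations due to Wilkins \cite{Wi} and to Seidel and Wilkins \cite{SW}.

\begin{Lem}\label{cartan}
Let $k\ge0$, $l\ge1$, $I\ge1$ and $L\le\infty$. Let $b\in C_k/T^L$ be an even cocycle. There is an even $S$-linear cochain map $\cQ_b:E_l/(T^L,u^I)\to E_{k+l}/(T^L,u^I)$ with these properties.
\begin{enumerate}
\item It descends to $u=\theta=0$. The induced map $A^L_{pl}\to A^L_{p(k+l)}$ differs from multiplication by $\pm b^p$ by a map annihilated by $T^\kappa$.
\item For a homogeneous cocycle $y\in C_l/T^L$ and $j=0,1$, the cocycles $\cQ_b\cP(y^{\otimes p}\theta^j)$ and $\pm\cP((by)^{\otimes p}\theta^j)$ are cohomologous. The sign depends on $y$ only through its parity.
\end{enumerate}
\end{Lem}
\begin{pf}{Lemma \ref{cartan}}
Let $(\Sigma,f)$ be the pair of pants with input weights $k$ and $l$. Take the cyclic $p$-fold cover of $\Sigma$ which is trivial over the first input and connected over the other two ends, and pull back $f$. This is a cylinder from weight $pl$ to weight $p(k+l)$ with $p$ further inputs of weight $k$. Its connection is flat and $\Z_p$-invariant. Couple (\ref{floer}) to gradient lines as in the definition of $\cP$, using one fixed Floer datum on all of the $p$ further ends. Insert $b$ at each of them. Since $b^{\otimes p}$ is an invariant cocycle, the count defines a cochain map $\cQ_b$.

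At $u=\theta=0$ the gradient line is constant, and we get the ordinary operation of a sphere with $p+1$ inputs. This is a product of the inputs, each twisted by a power of $\phi_*$. So Lemma \ref{comm} gives 1.

For an interior point $z\in\Sigma$, let $\Sigma_z$ be the cyclic $p$-fold cover which is branched at $z$, trivial over both inputs and connected over the output. It carries the pulled back flat connection. Move $z$ along the tree from the second input to the output. At one end of this path, $\Sigma_z$ breaks into the domain of $\cP$ followed by the domain of $\cQ_b$. At the other end it breaks into $p$ copies of $\Sigma$ followed by the domain of $\cP$. The coupled moduli spaces of this family give a homotopy between the two compositions, which proves 2.

The analysis is that of \cite[Section 6.4]{Su}. The action on the parameter sphere is free, so generic equivariant perturbations give transversality. Only finitely many powers of $u$ occur, so the perturbations can be taken small enough for all weights to lie in $\Lambda_0$. Weak monotonicity excludes sphere bubbles in moduli spaces of dimension at most one.
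\end{pf}

\subsection{Estimates for $p$-th powers}

For $\epsilon>0$ we define a valuation on $S[u^{-1}]$, and on its field of fractions, by
\[
v_\epsilon\Big(\sum f_iu^i\Big)=\min_i\,(\val f_i+i\epsilon).
\]
If $v_\epsilon(f)\ge c-O(\epsilon)$ as $\epsilon\to0$, then every $f_i$ has valuation at least $c$.

Fix a basis (\ref{normal}) of $C_l$, and put $F_l=(\overline C_l\oplus\overline C_l\theta)\otimes S[u^{-1}]$.

\begin{Lem}\label{frob}
There are a differential $d_F$ on $F_l$ and a cochain map $\Phi:F_l\to E_l[u^{-1}]$ with these properties.
\begin{enumerate}
\item $d_F$ kills $\bar a_i'\theta^j$ and $\bar c_i\theta^j$. It sends $\bar a_i\theta^j$ to a non-zero $\F_p$-multiple of $T^{p\beta_i}\bar a_i'$ times the monomial in $u^{\pm1},\theta$ of degree $j+1-p$.
\item $\Phi(\bar y\theta^j)=\cP(y^{\otimes p}\theta^j)$ for $y=a_i'$ and $y=c_i$.
\item For some $g>0$ we have $\Phi\equiv\Phi_0$ modulo $T^g$, where $\Phi_0(\bar y\theta^j)=\cP_0(\bar y^{\otimes p}\theta^j)$ for every basis element $y$. The matrix $\Phi_0$ is invertible over $\F_p((u))$.
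\item Every matrix $\Psi$ over $S[u^{-1}]$ with $\Psi\equiv\Phi_0$ modulo $T^g$ satisfies $v_\epsilon(\Psi^{\pm1})\ge-O(\epsilon)$.
\end{enumerate}
\end{Lem}
\begin{pf}{Lemma \ref{frob}}
Consider one summand $da=T^\beta a'$. Its $p$-th tensor power is $\bigoplus_{h=0}^pU_h\otimes\Lambda_0$, where $U_h$ is spanned over $\F_p$ by the words with $h$ letters $a'$. Write the Borel differential as $\delta+T^\beta\partial$, where $\delta$ consists of $1-\tau$ and $\mathrm{Nm}$. Give $a$ degree $0$ and $a'$ degree $1$.

For $0<h<p$ the $\F_p[\Z_p]$-module $U_h$ is free, so it is $\delta$-acyclic after inverting $u$. Starting with $z_0=a^{\otimes p}\theta^j$, we can therefore solve $\delta z_h=-\partial z_{h-1}$ for $0<h<p$ with homogeneous $z_h$. The differential of $z=\sum_{h<p}T^{h\beta}z_h$ is $T^{p\beta}\partial z_{p-1}$. By homogeneity, $\partial z_{p-1}$ is a multiple of $a'^{\otimes p}$ times the monomial of degree $j+1-p$. It is not zero. Otherwise $z$ would give a non-zero cohomology class at $T=1$, where the complex is acyclic. Put $\Phi(\bar a\theta^j)=\cP(z)$, and define $\Phi$ on the remaining generators by 2. This gives 1, 2 and the congruence in 3.

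The elements $\bar y^{\otimes p}\theta^j$ form a basis of the cohomology of $(\overline C_l^{\otimes p})^{eq}[u^{-1}]$, because the other words span a free $\F_p[\Z_p]$-module. By Theorem \ref{known}, $\Phi_0$ is injective. It is a square matrix, so it is invertible. For small $\epsilon$ we have $v_\epsilon(\det\Psi)=v_\epsilon(\det\Phi_0)=O(\epsilon)$, and Cramer's rule gives 4.
\end{pf}

The next statement is essentially \cite[Lemma 17]{Su}; see also \cite{CGG2}.

\begin{Cor}\label{growth}
All coefficients of $d_E$ on $E_l$ have valuation at least $p\beta(l)$. In particular, $\beta(pl)\ge p\beta(l)$.
\end{Cor}
\begin{pf}{Corollary \ref{growth}}
From $d_E=\Phi d_F\Phi^{-1}$ we get $v_\epsilon(d_E)\ge p\beta(l)-O(\epsilon)$.
\end{pf}

\begin{Prop}\label{power}
Let $k,l\ge1$ and $c\ge0$. Let $\kappa<L<\infty$, and assume that $\beta(k)$, $\beta(l)$ and $\beta(k+l)$ are at least $L$. If $b\in A^L_k$ is even and $b\,A^L_l\subset T^cA^L_{k+l}$, then
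\[
b^pA^L_{pl}\subset T^{\min(pc,\,L-\kappa)}A^L_{p(k+l)} .
\]
\end{Prop}
\begin{pf}{Proposition \ref{power}}
By Corollary \ref{growth}, the differentials of $E_l$ and $E_{k+l}$ vanish modulo $T^L$. Let $\Psi$ be the matrix with columns $\cP(y^{\otimes p}\theta^j)$, where $y$ runs over the basis of $C_l$. Given $\epsilon$, choose $I\ge L/\epsilon$ and lift $\cQ_b$ to a matrix over $S$. Each $(by)^{\otimes p}$ is divisible by $T^{pc}$. So Lemma \ref{cartan} gives $v_\epsilon(\cQ_b\Psi)\ge\min(pc,L)$. By Lemma \ref{frob},
\[
v_\epsilon(\cQ_b)\ge\min(pc,L)-O(\epsilon),
\]
where the error depends only on $\Psi$, and not on $I$. The part of $\cQ_b$ at $u=\theta=0$ satisfies the same bound, and it equals $\pm b^p$ modulo $T^{L-\kappa}$. Now let $\epsilon\to0$.
\end{pf}

\section{The limit algebra}

From now until the end of Section 5.1, $\phi$ is perfect and $x$ is a non-resonant elliptic fixed point. We pass to a limit of high iterates, in which the truncation at $T^L$ disappears.

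\begin{Def}
Let $t\ge2$ be an integer. A $t$-pair $(K,\sigma)$ consists of an integer $K>t$ and a local unit $\sigma\in A^t_K$ such that $|\an K|<1/t$ and $\beta(aK+i)\ge t$ for all integers $1\le a\le t$ and $|i|\le t$.
\end{Def}

\begin{Lem}\label{pairs}
For every $t$ there is a $t$-pair.
\end{Lem}
\begin{pf}{Lemma \ref{pairs}}
By Lemma \ref{ray}, the open set $\Gamma\cap(0,1/t)^n$ of $\Gamma$ is not empty. The rotation by $\alpha$ is minimal on $\Gamma$, so the integers $K$ with $|\an K|<1/t$ have bounded gaps. Choose such integers $K=p^s+O(1)$ with $s\to\infty$. By Lemma \ref{lip} and Corollary \ref{growth},
\[
\beta(aK+i)\ge\beta(ap^s)-O(1)\ge p^s\beta(a)-O(1)\longrightarrow\infty .
\]
For large $s$ take $\sigma=x_K$.
\end{pf}

For a $t$-pair and $1\le a<t$, multiplication by $\sigma$ is a map $A^t_{aK}\to A^t_{(a+1)K}$ of free $\Lambda_0/T^t$-modules of rank $r$. Let $\rho$ be the largest integer with the following property:
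\begin{quote}
There is $t_0$ such that, for every $t_0$-pair, one of these maps has a $\rho\times\rho$ minor which is non-zero in $\Lambda_0/T^{t_0}$.
\end{quote}
We have $\rho\ge1$ because $\sigma^2$ is a local unit, and $\rho\le r$ by Lemma \ref{pairs}. Fix such a $t_0$. By maximality, for each $t$ we can choose a $t$-pair $(K_t,\sigma_t)$ for which all minors of size $\rho+1$ of all these maps vanish.

Fix a non-principal ultrafilter on the set of $t$. Limits and the words ``almost all'' refer to it. A \emph{level} is a sequence of integers $k=(k_t)$, up to equality for almost all $t$. In $\prod_tA^t_{k_t}$, divide by the sequences which, for every $c$, are divisible by $T^c$ for almost all $t$. Then invert $T$. Call the result $\cA_k$. The same construction applied to $\Lambda_0$ gives a field $\mathbb L$ with the real valuation $\lim\val$.

By Lemma \ref{comm}, $\cA=\bigoplus_k\cA_k$ is an $\mathbb L$-algebra in which even elements are central. By (\ref{cont}), the element $e\in\cA_1$ is invertible.

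Let $K=(K_t)$ and $\sigma=(\sigma_t)\in\cA_K$. For integers $a$ and $i$, we call the level $aK+i$ \emph{positive} if $a>0$ and \emph{negative} if $a<0$. For these levels $A^t_{k_t}$ is free for almost all $t$, so $\cA_k=\mathbb L^r$. Also $\cA_0=H^*(M;\mathbb L)$. These spaces carry valuations, and $\val(yz)\ge\val y+\val z$ whenever the three levels involved are positive, negative or zero. We use valuations only at such levels.

A local unit in $\cA_k$ is the class of a sequence of local units. It has valuation $0$. An example is $x_k=(x_{k_t})$. Put $\an k=\lim\an{k_t}$. Then $\an{aK}=0$ for $a>0$, and $\an{aK+i}=\an i$ for $i\ne0$. Lemma \ref{unit} remains true in $\cA$.

\begin{Prop}\label{limit}
Let $k$ and $l$ be positive levels.
\begin{enumerate}
\item The map $\sigma:\cA_l\to\cA_{l+K}$ has rank at most $\rho$.
\item Let $\zeta\in\cA_k$ be a local unit with $|\an k|<1/t_0$. Then for some $1\le a<t_0$ the map $\zeta:\cA_{ak}\to\cA_{(a+1)k}$ has a $\rho\times\rho$ minor of valuation at most $t_0$.
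\item Let $b\in\cA_k$ be even, let $c\in\R$, and let $q$ be a power of $p$. If $\val(by)\ge\val y+c$ for all $y\in\cA_l$, then $\val(b^qy)\ge\val y+qc$ for all $y\in\cA_{ql}$.
\end{enumerate}
\end{Prop}
\begin{pf}{Proposition \ref{limit}}
For $l=aK$, part 1 follows from the choice of $(K_t,\sigma_t)$. The general case follows from $\cA_{aK+i}=e^i\cA_{aK}$. For part 2, note that $(k_t,\zeta_t\bmod T^{t_0})$ is a $t_0$-pair for almost all $t$, and that there are finitely many choices of $a$.

For part 3 it suffices to treat $q=p$. After multiplying $b$ by a power of $T$ we may assume that $\val b>0$ and $c>0$. For $0<c'<c$, Proposition \ref{power} applies to $b_t$ with the constant $c'$ and with $L=t$, for almost all $t$. Take the limit and let $c'\to c$.
\end{pf}

\section{Proof of the main theorem}

We first construct an invertible element of positive level. We then deduce the two parts of Theorem \ref{main}.

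\subsection{An invertible class}

We use two facts of linear algebra. By Gaussian elimination, every subspace of $\mathbb L^r$ has a basis in which the valuation is the least valuation of the coordinates. Suppose that an isomorphism between two such subspaces does not lower valuations and that its determinant in such bases has valuation $\delta$. Then $\delta\ge0$, and by Cramer's rule the inverse lowers valuations by at most $\delta$.

\begin{Prop}\label{wall}
Let $0<\eta<1$. There are even elements $w\in\cA_m$ and $\sigma_1$ of non-negative valuation, and a local unit $\sigma_2\in\cA_{m'}$, all of positive level, such that
\[
w\sigma_1=T^\delta\sigma_2,\qquad 0\le\delta\le\eta,\qquad|\an{-m}|<\eta,\qquad|\an{m'}|<\eta .
\]
\end{Prop}
\begin{pf}{Proposition \ref{wall}}
\emph{Step 1: the constants.} Take $\xi$ from Lemma \ref{ray}, and fix $\lambda>0$ with $\lambda|\xi|<1/t_0$. Choose powers $q_1<\dots<q_s$ of $p$ with $q_1\ge4/\lambda$ and $s\lambda\eta/8>t_0$. Choose an integer $Q>q_s|\xi|/\eta$ prime to $p$, and put $G=\lfloor\lambda Q\rfloor$.

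Let $q\in\{q_1,\dots,q_s\}$, let $c$ be a positive integer prime to $p$, and put $\mu=\lfloor Qc/q\rfloor$. Since $Qc/q$ is not an integer, both $c-q\mu/Q$ and $q(\mu+1)/Q-c$ lie in $(0,q/Q)$. So $-q\mu\xi/Q$ and $q(\mu+1)\xi/Q$ lie in $(0,\eta)^n$ modulo $\Z^n$. By Lemma \ref{ray}, we can choose an integer $k\ne0$ with $\an k$ so close to $\xi/Q$ that $G|\an k|<1/t_0$ and
\begin{equation}\label{angles}
|\an{-q\mu k}|<\eta,\qquad|\an{q(\mu+1)k}|<\eta
\end{equation}
for each of the finitely many such pairs $(q,c)$ with $\mu<t_0G$.

\emph{Step 2: a step with small loss.} Put $h=2K+k$ and $\zeta=\sigma x_{K+k}\in\cA_h$. Then $\zeta^G$ is a local unit. By part 2 of Proposition \ref{limit}, for some $1\le a<t_0$ the map
\[
\zeta^G:\cA_{aGh}\to\cA_{(a+1)Gh}
\]
has a $\rho\times\rho$ minor of valuation at most $t_0$. For $\mu\ge1$ put
\[
W_\mu=\sigma\cA_{\mu h-K}\subset\cA_{\mu h}.
\]
Then $\zeta\cA_{\mu h}\subset W_{\mu+1}$, and $\dim W_\mu\le\rho$ by part 1 of the same proposition. The map $\zeta^G$ factors through all the maps $\zeta:W_\mu\to W_{\mu+1}$ with $aG<\mu<(a+1)G$. So these are isomorphisms of $\rho$-dimensional spaces. The valuations $\delta_\mu\ge0$ of their determinants satisfy
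\begin{equation}\label{sum}
\sum_{aG<\mu<(a+1)G}\delta_\mu\le t_0 .
\end{equation}

For fixed $q$, the condition $aG<\lfloor Qc/q\rfloor<(a+1)G$ says that $c$ lies in a half-open interval of length $q(G-1)/Q\ge\lambda q/2\ge2$. This interval contains at least $\lambda q/8$ integers prime to $p$. Different pairs $(q,c)$ give different fractions $c/q$. They give different values of $\mu$ because $Q>q_s$. If $\delta_\mu>\eta/q$ held for all these pairs, the sum in (\ref{sum}) would exceed $s\lambda\eta/8>t_0$. Hence we can fix a pair $(q,c)$ with
\[
q\delta_\mu\le\eta .
\]

\emph{Step 3: division by $\zeta$.} Put $\sigma'=\sigma^2e^k\in\cA_h$. It maps $W_\mu$ to $W_{\mu+1}$. So there is $X\in\mathrm{End}(W_\mu)$ with $\zeta Xy=\sigma'y$. By commutativity, $\zeta^iX^iy=\sigma'^iy$ for all $i\ge0$. The Cayley-Hamilton theorem gives $X^\rho=\sum_{i<\rho}f_iX^i$ with $f_i\in\mathbb L$. Put
\[
b'=e^{-\rho k}\sum_{i<\rho}f_i\,\sigma'^i\zeta^{\rho-1-i},\qquad b=\sigma b'\in\cA_{(2\rho-1)K-k}.
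\]
Multiplying the Cayley-Hamilton relation by $e^{-\rho k}\zeta^\rho$ gives
\begin{equation}\label{div}
b'\zeta y=\sigma^{2\rho}y\qquad(y\in W_\mu).
\end{equation}
Let $l=(\mu+1)h-K$ and $v\in\cA_l$. Then $\sigma v\in W_{\mu+1}$. So $\sigma v=\zeta y$ for some $y\in W_\mu$ with $\val y\ge\val v-\delta_\mu$. By (\ref{div}) we have $bv=\sigma^{2\rho}y$. Therefore
\[
\val(bv)\ge\val v-\delta_\mu\qquad(v\in\cA_l).
\]
We have no bound on $\val b$ itself, and we need none.

\emph{Step 4: the $q$-th power.} By part 3 of Proposition \ref{limit}, the element
\[
w=T^{q\delta_\mu}b^qx_{ql}
\]
has non-negative valuation. Its level is $m=2q(\rho+\mu)K+q\mu k$. Apply (\ref{div}) to $y=\sigma^{2\mu}e^{\mu k}\in W_\mu$, multiply by $\sigma$ and cancel $e^{\mu k}$. This gives $b\zeta\sigma^{2\mu}=\sigma^{2\rho+2\mu+1}$. Hence $w\sigma_1=T^{q\delta_\mu}\sigma_2$, where
\[
\sigma_1=(\zeta\sigma^{2\mu})^q,\qquad\sigma_2=\sigma^{q(2\rho+2\mu+1)}x_{ql}.
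\]
Here $\val\sigma_1\ge0$, and $\sigma_2$ is a local unit whose level $m'$ satisfies $\an{m'}=\an{q(\mu+1)k}$. The bounds on the angles are (\ref{angles}).
\end{pf}

\begin{Prop}\label{inv}
There is an invertible element $w\in\cA_m$ of positive level. Consequently $N(\phi^k;\F_p)=B(M;\F_p)$ for all $k\ne0$, and all the differentials of the complexes $C_k$ vanish.
\end{Prop}
\begin{pf}{Proposition \ref{inv}}
Put $D=2n+1$. Apply Proposition \ref{wall} with $2D\eta<1$ and $D^2\eta<\hbar$. The element $y=x_{-m}w\in\cA_0$ has non-negative valuation, and
\[
y^D\sigma_1^D=T^{D\delta}(x_{-m}\sigma_2)^D .
\]
By Lemma \ref{unit}, $(x_{-m}\sigma_2)^D$ is a local unit. Hence $\val(y^D)\le D\eta$.

Write $y=c+\nu$ with $c\in\mathbb L$ and $\nu\in H^{>0}(M;\mathbb L)$. Both have non-negative valuation. The $D$-th cup power of $\nu$ vanishes, so $\val(\nu^D)\ge\hbar$. Since $\val(y^D-\nu^D)\ge\val c$, we obtain $\val c\le D\eta$. Then $\val(\nu^D/c^D)>0$, so $c^D+\nu^D$ is invertible in the finite-dimensional algebra $\cA_0$. As $D$ is odd, $y$ divides $c^D+\nu^D$. So $y$ is invertible, and therefore so is $w$.

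Multiplication by $w$ is an isomorphism $\cA_0\to\cA_m$. Hence $r=B(M;\F_p)$.
\end{pf}

\subsection{The number of fixed points}

\begin{pf}{Theorem \ref{main}, part 1}
The hypotheses pass to iterates, so it suffices to treat $k=1$. Choose $d$ such that $\phi^d$ is perfect. Choose a prime $p\nmid d$ with $B(M;\F_p)=B(M;\Q)$. By Proposition \ref{inv} applied to $\phi^d$, the module $A^\infty_k$ has no torsion when $d$ divides $k$. By (\ref{cont}), $T^{\kappa d}$ kills the torsion of every $A^\infty_k$.

Suppose that $N(\phi;\F_p)>B(M;\F_p)$. Since $\dim\overline C_{p^s}=\dim\overline C_1$, every $A^\infty_{p^s}$ has torsion. Corollary \ref{growth} gives $p^s\beta(1)\le\beta(p^s)\le\kappa d$ for all $s$, which is impossible. The universal coefficient theorem now gives
\[
B(M;\Q)\le N(\phi;\Q)\le N(\phi;\F_p)=B(M;\Q).
\]
\end{pf}

\subsection{The fundamental group}

\begin{pf}{Theorem \ref{main}, part 2}
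We may assume that $\phi$ is perfect. Put $\pi=\pi_1(M)$.

Suppose first that $\pi$ is finite and non-trivial. It contains a subgroup $\Z_p$ for some prime $p$. Let $\widetilde M$ be the universal cover and $M'=\widetilde M/\Z_p$. Both are closed and weakly monotone. Lift $\phi$ to both, and take a common perfect iterate of the two lifts. Each fixed point in $M'$ then has $p$ fixed points above it, with the same local Floer cohomology. By Proposition \ref{inv},
\[
B(\widetilde M;\F_p)=p\,B(M';\F_p).
\]
On the other hand, the local system $\F_p[\Z_p]$ on $M'$ has a filtration with $p$ trivial quotients. So $\dim H^i(\widetilde M;\F_p)\le p\dim H^i(M';\F_p)$ for each $i$. For $i=0$ the inequality is strict, which is a contradiction.

Now suppose that $\pi$ is infinite, and fix any $p$. Represent suitable multiples of $w$ and $w^{-1}$ from Proposition \ref{inv} by sequences. For some constant $C$ and almost all $t$, we get classes $w_t$ and $w_t'$ of levels $m_t$ and $-m_t$ with $w_t'w_t\equiv T^C$ modulo $T^{C+1}$. The differentials vanish, so these classes lift to $A^\infty$. After multiplying $w_t'$ by a unit of $A_0^\infty$, we have
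\begin{equation}\label{ww}
w_t'w_t=T^C,\qquad m_t\to\infty .
\end{equation}
The non-contractible part of each $C_k$ is zero, since it is acyclic over $\Lambda$ and has zero differential.

Let $\widetilde C_k$ be the Floer complex of contractible orbits with local coefficients $\F_p[\pi]$. It is generated by the lifts of the orbits to $\widetilde M$, and its operations count the lifts of the same curves. Each $\widetilde C_k/T^L$ is free over the group ring $(\Lambda_0/T^L)[\pi]$. The sum $\bigoplus_kH(\widetilde C_k/T^L)$ is an $A^\infty$-module, and this action commutes with $\pi$. Its summand for $k=0$ is $H_c^*(\widetilde M;\F_p)\otimes\Lambda_0/T^L$.

For $l\ge1$ let $\widetilde\beta(l)>0$ be the valuation of the differential of $\widetilde C_l$. We claim that $\widetilde\beta(pl)\ge p\widetilde\beta(l)$. Let $0<\beta\le\widetilde\beta(l)$ be finite. For each lifted generator $a$ write $da=T^\beta a'$. The construction in Lemma \ref{frob} gives $z\equiv a^{\otimes p}\theta^j$ modulo $T^\beta$ whose differential is divisible by $T^{p\beta}$. The elements $\cP(z)$, computed in $\widetilde M$, are the columns of a matrix $\widetilde\Phi$. Modulo some $T^g$ it is a direct sum of copies of $\Phi_0$, because solutions of zero energy are local. The geometric series inverts it in the $v_\epsilon$-completion, with $v_\epsilon(\widetilde\Phi^{-1})\ge-O(\epsilon)$. Since $d_E\widetilde\Phi$ is divisible by $T^{p\beta}$, the claim follows as in Corollary \ref{growth}.

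Fix a finite $0<\beta_0\le\widetilde\beta(1)$ and an index $t$ as in (\ref{ww}). Write $p^s=am_t+i$ with $0\le i<m_t$, and put $L=p^s\beta_0$. By the claim, $H(\widetilde C_{p^s}/T^L)$ is free over the group ring. As $\pi$ is infinite, it has no non-zero invariant element. But the generator $y$ of $H^{2n}_c(\widetilde M;\F_p)\otimes\Lambda_0/T^L$ is invariant. So $w_t^ae^iy=0$. By (\ref{cont}) and (\ref{ww}) we get $T^{aC+i\kappa}y=0$. Hence
\[
p^s\beta_0\le p^sC/m_t+m_t\kappa .
\]
Letting $s\to\infty$ gives $\beta_0\le C/m_t$. This is false for large $m_t$.
\end{pf}

\section{The four-dimensional case}

It remains to prove Theorem \ref{four}. We show that in the absence of a non-resonant elliptic point, the dynamics forces the quantum cohomology to be semisimple.

\begin{Prop}\label{semi}
Let $M$ and $\phi$ satisfy the hypotheses of Theorem \ref{four}, and suppose that $\phi$ has no non-resonant elliptic periodic point. Then $QH^{ev}(M;\Lambda)$ is semisimple for every odd prime $p$.
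\end{Prop}
\begin{pf}{Proposition \ref{semi}}
Put $h=(p-1)/2$.

\emph{Step 1: the local products.} By Dirichlet's theorem we may replace $\phi$ by a perfect iterate for which all eigenvalues at all fixed points have very small arguments. A fixed point $x$ has zero, one or two pairs of eigenvalues on the unit circle, with non-zero angles $\alpha_j\in(-1/p,1/p)$. If there are two, they satisfy a resonance relation. The angles are small, so this relation reads $m_1\alpha_1+m_2\alpha_2=0$, and they have opposite signs. Therefore
\[
m(x)=2-\sum_j\mathrm{sign}\,\alpha_j\in\{1,2,3\}.
\]
In a trivialization along the orbit, $\mu_{CZ}(x_k)=k\mu_0+\sum_j(2\lfloor k\alpha_j\rfloor+1)$ with $\mu_0$ even. So $m(x)$ has the parity of $x$, and $p\deg x_1-\deg x_p=2h\,m(x)$.

Apply Lemma \ref{frob} with $l=1$. The local equivariant product preserves degrees. By part 3 of Theorem \ref{known}, the matrix $\Phi_0$ is therefore diagonal:
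\[
\Phi_0(x_1\theta^j)\in\F_p^\times\cdot u^{h\,m(x)}x_p\theta^j .
\]
On $\overline C_1^{ev}$ it equals $u^{2h}\Delta$, with $\Delta$ a constant invertible matrix. Give the basis vector $x_1\theta^j$ of $F_1$ the valuation $h\,m(x)\epsilon$. For small $\epsilon$, both $\Phi_0$ and $\Phi$ are then $v_\epsilon$-isometries from $F_1$ to $E_1$, over the field of fractions of $S$.

\emph{Step 2: a normal form for $E_1$.} The differential $d_F$ is $u^{-h}$ times a matrix over $\Lambda_0$, and it only connects fixed points of opposite parity. For such points $m(x')-m(x)\le1$. So the entries of $\Phi_0d_F\Phi_0^{-1}$ lie in $\Lambda_0[u^{-1}]$. For $j$ at most its rank, let $s_j$ be the least valuation of a coefficient of one of its $j\times j$ minors. This matrix is conjugate to $d_E$ by an isometry. Hence, for small $\epsilon$,
\[
s_j-O(\epsilon)\le v_\epsilon\big(\textstyle\bigwedge^jd_E\big)\le s_j .
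\]
By the first inequality, all $j\times j$ minors of $d_E$ lie in $T^{s_j}S$. By the second, one of them is $T^{s_j}$ times a unit of the local ring $S$. Gaussian elimination therefore makes $d_E$ diagonal, with powers of $T$ as its non-zero entries.

So $E_1$ is a direct sum of complexes $S\xrightarrow{T^\beta}S$ and a free module $\mathcal H$ with zero differential. Let $Z$ be the module of cocycles, and let $Z'\subset Z$ consist of those whose class is $T$-torsion. Both are direct summands of $E_1$, and $\mathcal H\cong Z/Z'$. The cohomology of $E_1/u^I$ modulo $T$-torsion is $\mathcal H/u^I$.

Reduce all coefficients modulo $\mathfrak m$. Comparing ranks with $F_1$, we see that $\overline Z{}'$ is the direct summand of $\overline E_1$ which is spanned, after inverting $u$, by the $\Phi_0(\bar a_i'\theta^j)$. Likewise $\overline Z$ is spanned by these and the $\Phi_0(\bar c_i\theta^j)$.

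Let $V\subset\overline C_p$ be the space of reductions of those cocycles of $C_p$ whose class is torsion. It has dimension $\frac12(r-B(M;\F_p))$. Setting $u=\theta=0$ maps $\overline Z{}'$ into $V$. Since $\overline Z{}'$ splits according to parity and to the power of $\theta$, its image has the same dimension as $V$. Hence
\begin{equation}\label{V}
V^{ev}=\mathrm{span}\{\Delta\bar a_i'\mid a_i'\text{ even}\}.
\end{equation}

\emph{Step 3: there are no nilpotent elements.} Suppose that $b\ne0$ is an even quantum cohomology class with $b^2=0$. If $by\ne0$ for an odd class $y$, then Poincar\'e duality gives an odd $y'$ with $byy'\ne0$, and we replace $b$ by $byy'$. Long products of odd classes vanish, so this process stops. Thus we may assume that $b\cdot QH^{odd}=0$ and that $b\in C_0$.

Modulo torsion write $bc_i=\sum_{i'}\lambda_{ii'}c_{i'}$ in $A_1^\infty$. This matrix is not zero, and it involves only even basis elements. Let $\gamma$ be its valuation, attained in the row $i=i_0$. Put $\bar y=\bar c_{i_0}$, and let $\bar y'\ne0$ be the reduction of $T^{-\gamma}\sum\lambda_{i_0i'}c_{i'}$. By Step 2 there are even elements $Y,Y'\in Z$ with reductions $\Delta\bar y$ and $\Delta\bar y'$. For small $\epsilon$,
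\begin{equation}\label{Y}
v_\epsilon(Y-u^{-2h}\Phi\bar y)>0,\qquad v_\epsilon(Y'-u^{-2h}\Phi\bar y')>0 .
\end{equation}
Indeed, these differences have all coefficients in $\mathfrak m$ and only finitely many non-positive powers of $u$.

Fix such an $\epsilon$, and apply Lemma \ref{cartan} with $k=0$, $l=1$, $L=\infty$ and $I$ very large. The mixed terms in the $p$-th tensor power of a sum of cocycles are norms of cocycles. They become exact after inverting $u$. So in $\mathcal H/u^I$ we have
\[
\cQ_b\Phi(\bar c_i\theta^j)=\pm\sum_{i'}\lambda_{ii'}^p\,\Phi(\bar c_{i'}\theta^j).
\]
Lift $\cQ_b$ to an endomorphism of $\mathcal H$. The even cohomology of $F_1$ is the orthogonal sum of the span of the even $\bar c_i$ and the span of the $\bar c_i\theta$ with $c_i$ odd. The matrix $(\lambda_{ii'}^p)$ kills the second summand. In the first summand the $\bar c_i$ are orthogonal and have equal valuation, because $m(x)=2$ for every even $x$. As $\Phi$ is an isometry and $I$ is large, $\cQ_b$ raises $v_\epsilon$ by at least $p\gamma$ on the even part of $\mathcal H$. Together with (\ref{Y}), this gives
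\[
v_\epsilon(\cQ_bY\mp T^{p\gamma}Y')>p\gamma\qquad\text{in }\mathcal H .
\]

Now set $u=\theta=0$ and work in $A_p^\infty$ modulo torsion. There $\cQ_b$ becomes multiplication by $\pm b^p=0$. So the class of $Y'|_{u=\theta=0}$ vanishes modulo torsion and $\mathfrak m$. This means that $\Delta\bar y'\in V$. But $\bar y'$ is a non-zero combination of the even $\bar c_i$, which contradicts (\ref{V}).

So the finite-dimensional commutative algebra $QH^{ev}(M;\Lambda)$ is reduced, and hence it is a product of fields.
\end{pf}

To finish we quote three results. Call $M$ \emph{geometrically uniruled} if, for every compatible $J$, each point lies on a non-constant $J$-holomorphic sphere.
\begin{itemize}
\item Suppose that $M$ is weakly monotone, that $QH^{ev}(M;\Lambda)$ is semisimple over the ground field $\F_p$, and that $\phi$ has finitely many periodic points. Then the contractible fixed points of $\phi$, counted homologically, number $B(M;\F_p)$ \cite{AL}.
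\item If $\phi$ has finitely many periodic points and $N(\phi^{p^s};\F_p)=B(M;\F_p)$ for all $s\ge1$, then $M$ is geometrically uniruled \cite{BSWX}.
\item A geometrically uniruled four-manifold is rational, or it is a possibly trivial blow-up of a ruled surface over a base of positive genus. Indeed, for generic $J$ a generic point lies on a simple sphere with $c_1\ge2$, and McDuff's theorem applies (\cite{Mc}; see also \cite[Chapter 7]{We}).
\end{itemize}

\begin{pf}{Theorem \ref{four}}
Replace $\phi$ by a perfect iterate. Its number of periodic points is then $N(\phi;\mathbb K)$ for any field $\mathbb K$.

Suppose that there is a non-resonant elliptic point. By Theorem \ref{main}, this number is $B(M;\Q)$ and $M$ is simply connected. By Proposition \ref{inv} and \cite{BSWX}, $M$ is geometrically uniruled. Hence it is rational.

Otherwise, Proposition \ref{semi} shows that $QH^{ev}(M;\Lambda)$ has no nilpotent elements for odd $p$. So the point class has non-zero quantum square, and $M$ is geometrically uniruled. A blow-up of a ruled surface over a base of positive genus has two classes in $H^1$ with non-zero cup product. Their quantum product would be a non-zero even nilpotent element. Hence $M$ is rational. In particular all orbits are contractible, and \cite{AL} gives $N(\phi;\F_p)=B(M;\F_p)=B(M;\Q)$.
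\end{pf}

\end{document}
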